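\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
We construct a minimal, uniquely ergodic, volume preserving $C^\infty$ diffeomorphism of zero topological entropy that satisfies the classical central limit theorem and Donsker's invariance principle for all smooth observables. A special flow over it has the same properties and is weak mixing.
\end{abstract}

\title[Strict Ergodicity and the Central Limit Theorem]{A Strictly Ergodic Diffeomorphism Satisfying the Classical Central Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

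In 1960 Sinai proved a central limit theorem for geodesic flows in constant negative curvature \cite{Sinai}. Gaussian fluctuations have since been counted among the signs of chaos in smooth dynamics. Following \cite{DDKN}, we say that a volume preserving diffeomorphism $F$ of a compact manifold satisfies the \emph{classical central limit theorem} (CLT) if, for every smooth real $A$ of mean zero, the normalized Birkhoff sums
$$\frac{S_NA}{\sqrt N}=\frac1{\sqrt N}\sum_{n=0}^{N-1}A\circ F^n$$
converge in law to a centered Gaussian whose variance is not zero for all $A$. How complicated must the dynamics of such a map be?

Thouvenot asked whether it must have positive entropy. Dolgopyat, Dong, Kanigowski and N\'andori gave zero entropy examples of class $C^r$ for each finite $r$ \cite{DDKN}. Dolgopyat, Fayad and Kanigowski then found analytic flows of zero metric entropy with the classical CLT \cite{DFK}. The recent preprint \cite{New} gives an analytic flow of zero topological entropy which, together with its time-one map, satisfies the classical CLT. It also obtains Brownian limits.

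Zero entropy still allows many different statistical behaviors of orbits. For instance, the examples of \cite{DDKN} and \cite{DFK} have a Weyl chamber flow in the fiber, and each compact orbit of that flow produces a proper closed invariant set. At the other extreme are the uniquely ergodic systems, in which \emph{every} orbit is equidistributed. The familiar ones do not satisfy the CLT. Diophantine translations have bounded Birkhoff sums, while skew shifts and horocycle flows have non-Gaussian limit laws \cite{GM,BF}. Gaussian limits are known for specially chosen observables \cite{BD}. Whether a uniquely ergodic diffeomorphism can satisfy the classical CLT has, to our knowledge, remained open even in finite smoothness. We show that it can.

Our proof of weak mixing draws on the work of Fayad and Windsor on special flows over rotations \cite{FW}. They organize Birkhoff sums around a lacunary sequence of returns $q_j$. Each return governs its own range of times through a geometric progression. They then tune a lacunary sum to have variance of order one, and use the near independence of its terms \cite{SZ} to exclude eigenvalues.

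Returns play a similar role in our construction on a five dimensional Heisenberg nilmanifold. There the ratio of the geometric progression is equidistributed on the circle, so a return forces cancellation at most points. On the circle the range governed by $q_j$ ends at $q_{j+1}$. On the nilmanifold we can make it last until $q_{j+2}$, so that the ranges overlap. As a result all smooth Birkhoff sums are $o(\sqrt N)$ in probability. Nevertheless, a lacunary series adapted to the returns gives a vector valued cocycle whose sums tend to infinity at every point. This cocycle drives a skew product with homogeneous fibers. The same lacunary series, with the variance tuning of \cite{FW}, gives weak mixing of a special flow.

Several other ideas are borrowed. Producing the Gaussian law in an exponentially mixing fiber over a base with small Birkhoff sums is the strategy of \cite{DDKN}, and the cumulant argument is that of Bj\"orklund and Gorodnik \cite{BG}. Overlapping ranges of approximation go back to Khintchine's singular vectors \cite{Kh} and to Yoccoz \cite{Yo}. Category arguments for minimal skew products appear in \cite{GW} and, with homogeneous fibers, in \cite{He}.

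\section{A Limit Theorem for Strictly Ergodic Systems}

We say that $F$ satisfies the \emph{invariance principle} if the following holds. For every smooth real $A$ of mean zero, the polygonal line through the points $(n/N,S_nA/\sqrt N)$, $0\le n\le N$, converges in law in $C[0,1]$ to $\sigma(A)$ times a standard Brownian motion, and $\sigma(A)>0$ for some $A$. This implies the classical CLT. For flows, sums are replaced by integrals.

\begin{thm}\label{thm:map}
There is a $C^\infty$ diffeomorphism $F$ of a closed connected manifold, preserving a smooth volume, such that
\begin{enumerate}
\item $F$ is minimal and uniquely ergodic,
\item $F$ has zero topological entropy,
\item $F$ satisfies the invariance principle.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:flow}
There is a weak mixing, volume preserving $C^\infty$ flow on a closed connected manifold with the same three properties.
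\end{thm}

Both rest on the following result about nilsystems.

\begin{thm}\label{thm:base}
There is a translation $T$ of a five dimensional Heisenberg nilmanifold $X$, with Haar measure $\mu$, such that
\begin{itemize}
\item[{[B1]}] $\|S_NA\|_\infty\le N^{1/2+o(1)}$ for every $A\in C^\infty(X)$ of mean zero,
\item[{[B2]}] $N^{-1/2}\max_{n\le N}|S_nA|\to0$ in probability for every such $A$,
\item[{[B3]}] there are real functions $\tau_1,\dots,\tau_{96}\in C^\infty(X)$ of mean zero, and $N_0$, such that
$$\max_i S_N\tau_i(p)\ge N^{1/4}\qquad\text{for all }p\in X,\ N\ge N_0.$$
\end{itemize}
\end{thm}

By [B1], $T$ is uniquely ergodic, and hence minimal. Motivated by Katok's conjecture on cohomological rigidity, \cite[Section 2]{DFK} asks for a $C^\infty$ diffeomorphism whose smooth mean zero Birkhoff sums are all $o(\sqrt N)$ in probability but not all bounded. Theorem \ref{thm:base} gives a minimal, algebraic solution. In view of \cite{New}, we claim no priority for that problem without these additional properties.

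\subsection{The Examples}\label{sec:examples}
Let $G=SL_2(\R)^{96}$ and let $\Lambda$ be an irreducible cocompact lattice in $G$. One may take the norm one units of an order in a quaternion division algebra over a totally real field of degree $96$, split at every real place. Let $Y=G/\Lambda$, with Haar probability measure $\nu$. Put
$$h(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad d(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}.$$
For $\xi\in C^\infty(X,\R^{96})$ define a diffeomorphism of $M=X\times Y$ by
\begin{equation}\label{eq:F}
F_\xi(p,y)=(Tp,g(p)y),\qquad g(p)=\bigl(h(\xi_i(p))\,d(\tau_i(p))\bigr)_{i=1}^{96}.
\end{equation}
It preserves $\mu\times\nu$. We prove Theorem \ref{thm:map} for a residual set of $\xi$. The flow of Theorem \ref{thm:flow} is the special flow over $F_\xi$ under one of the $\tau_i$ plus a constant.

\section{The Tools}

We write $e(t)=e^{2\pi it}$. The letters $c,C$ denote positive constants that may change from line to line.

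\subsection{Arithmetic}

Let $a_j$, $j\ge2$, be integers with $100^j\le a_j<2\cdot100^j$. Our substitute for the continued fraction algorithm is the recurrence
\begin{equation}\label{eq:rec}
u_{j+1}=a_ju_j+a_{j-1}u_{j-2}-u_{j-3},\qquad j\ge3.
\end{equation}
The link between symmetric difference equations of this kind and symplectic forms is well known, see \cite{CO}.

Let $(q_j)$ be the solution with $(q_0,q_1,q_2,q_3)=(0,0,0,1)$. For a nonzero real solution $u$ put $U_j=\max(|u_j|,|u_{j-1}|,|u_{j-2}|)$. We say that $u$ \emph{escapes at} $J\ge3$ if $|u_J|\ge U_{J-1}$.

\begin{lem}\label{lem:escape}
We have $q_{j+1}\asymp a_jq_j$ and $\log q_j\asymp j^2$ for $j\ge4$. Every solution has the form $u_j=\ell(u)q_j+O(4^{-j})$ with $\ell(u)\in\R$. If $u$ escapes at $J$, then $|\ell(u)|\asymp|u_J|/q_J$ with absolute constants.
\end{lem}

\begin{proof}
Suppose $u$ escapes at $J$. By induction it escapes at every $j\ge J$, and
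$$|u_{j+1}/u_j-a_j|\le a_{j-1}+1\le a_j/2 .$$
For $j>J$ we therefore have $|u_j|\ge\frac12a_{j-1}\max(|u_{j-2}|,|u_{j-3}|)$, which improves the bound to $|u_{j+1}/u_j-a_j|\le3$. Since $\sum1/a_j$ converges, $|u_j|\asymp|u_J|a_J\cdots a_{j-1}$. This applies to $q$ with $J=3$.

Now prescribe $u_0,u_1,u_2$ and rewrite \eqref{eq:rec} as
$$u_j=(u_{j+1}-a_{j-1}u_{j-2}+u_{j-3})/a_j,\qquad j\ge3.$$
The right side defines a contraction for the norm $\sup_j4^j|u_j|$, because $(\frac14+16a_{j-1}+64)/a_j<\frac12$. We obtain a three dimensional space of solutions that are $O(4^{-j})$. Together with $q$ it spans all solutions. Finally $\ell(u)=\lim u_j/q_j$, which gives the last claim.
\end{proof}

Let $\gamma_0,\dots,\gamma_3$ be the standard basis of $\Z^4$, and continue this sequence by \eqref{eq:rec}. Any four consecutive $\gamma_j$ form a basis of $\Z^4$. Define an integral alternating form $\omega$ on $\R^4$ by imposing
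\begin{equation}\label{eq:omega}
\omega(\gamma_j,\gamma_{j+1})=0,\qquad\omega(\gamma_j,\gamma_{j+2})=1,\qquad\omega(\gamma_j,\gamma_{j+3})=a_{j+2}
\end{equation}
on $\gamma_0,\dots,\gamma_3$. Its Pfaffian is $-1$, so it is nondegenerate. The relations \eqref{eq:omega} then hold for all $j$. Indeed, if they hold among $\gamma_{j-3},\dots,\gamma_j$, then \eqref{eq:rec} gives
$$\omega(\gamma_j,\gamma_{j+1})=-a_{j-1}+a_{j-1}=0,\quad \omega(\gamma_{j-1},\gamma_{j+1})=1,\quad \omega(\gamma_{j-2},\gamma_{j+1})=a_j.$$

By Lemma \ref{lem:escape} there is $v\in\R^4$, with last coordinate $1$, such that
\begin{equation}\label{eq:approx}
\gamma_j=q_jv+\delta_j,\qquad|\delta_j|\le C4^{-j},\qquad|\omega(\gamma_j,v)|\le C/q_{j+2}\qquad(j\ge1).
\end{equation}
For the last bound, note that the solution $u_i=\omega(\gamma_j,\gamma_i)$ takes the values $0,0,0,1$ at $i=j-1,\dots,j+2$, and that $\ell(u)=\omega(\gamma_j,v)$.

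\begin{lem}\label{lem:dioph}
One can choose the $a_j$ and $\theta\in[1,2]$ so that $\alpha=\theta v$ is Diophantine. That is, for some integer $b\ge1$,
$$\dist(k\cdot\alpha,\Z)\ge c|k|^{-b}\qquad\text{for all }k\in\Z^4\setminus\{0\}.$$
\end{lem}

\begin{proof}
Choose the $a_j$ independently and uniformly in their ranges. Fix $k\ne0$ and let $u_j=k\cdot\gamma_j$. This is an integer solution with $\ell(u)=k\cdot v$. Let $E_J$ be the event that it escapes at none of $3,\dots,J$. On $E_J$ we have
$$|k|\ge U_2\ge U_3\ge\dots\ge U_{J-1}\ge1.$$

Condition on $a_2,\dots,a_{i-1}$, which determine $u_0,\dots,u_i$. If $u_i\neq0$, at most $3U_i/|u_i|$ values of $a_i$ give $|u_{i+1}|<U_i$. Put
$$w_i=\max\bigl(1,100^i|u_i|/(3U_i)\bigr),$$
with $w_i=1$ if $u_i=0$. Successive conditioning gives $\E(1_{E_J}w_3\cdots w_{J-1})\le1$.

Take $J=3n+3$ and work on $E_J$. For $1\le r\le n$, some $i\in\{3r,3r+1,3r+2\}$ has $|u_i|=U_{3r+2}$. For this index $w_i\ge100^{2r}U_{3r+2}/U_{3r-1}$. The product of these bounds telescopes, so
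$$\Prob(E_{3n+3})\le|k|\,100^{-n^2}.$$
Letting $n\to\infty$ shows that almost surely $k\cdot v\ne0$ for all $k\neq0$. Next take the least $n\ge1$ with $100^{n^2}\ge|k|^6$. The probability is then at most $|k|^{-5}$, and $q_{3n+3}\le C|k|^C$. By the Borel--Cantelli lemma and Lemma \ref{lem:escape}, almost surely $|k\cdot v|\ge c|k|^{-C}$ for all $k\ne0$.

Fix such a sequence $(a_j)$. The set of $\theta\in[1,2]$ with $\dist(\theta k\cdot v,\Z)<\epsilon$ has measure at most $C\epsilon(1+1/|k\cdot v|)$. A second use of the Borel--Cantelli lemma shows that almost every $\theta$ works.
\end{proof}

We fix these choices. Call an integer $s\ge1$ a \emph{return} if $|\gamma(s)-s\alpha|\le1/4$ for some $\gamma(s)\in\Z^4$, and put $\eta(s)=\omega(\gamma(s),\alpha)$. The numbers $\eta(s)$ are bounded. Since $|\alpha|\ge1$, the vectors $\gamma(s)$ are nonzero and distinct.

\begin{lem}\label{lem:returns}
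There is $c_0\in(0,1)$ such that, for large $j$ and $N\le c_0q_j$,
$$\sum_s\frac1{|\eta(s)|}\le Cj^2q_{j+1},\qquad N+\sum_s\min\Bigl(N,\frac1{|\eta(s)|}\Bigr)\le Cj^24^{-j}q_{j+1},$$
where the sums run over the returns $s<N$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the set of nonzero $\gamma\in\Z^4$ of the form $tv+\delta$ with $|t|\le2c_0q_j$ and $|\delta|\le1$. It contains the vectors $\gamma(s)$, $s<N$, and their nonzero differences. For $\gamma\in\mathcal B$, \eqref{eq:approx} gives
\begin{equation}\label{eq:pair}
\begin{split}
\omega(\gamma,\gamma_i)&=q_i\omega(\gamma,v)+t\omega(v,\gamma_i)+\omega(\delta,\delta_i)\\
&=q_i\omega(\gamma,v)+O(c_0q_j/q_{i+2}+4^{-i}).
\end{split}
\end{equation}
For small $c_0$ and large $j$ the error is less than $1/2$ when $j-2\le i\le j+1$. The four corresponding integers $\omega(\gamma,\gamma_i)$ determine $\gamma$, so they do not all vanish. Hence $|\omega(\gamma,v)|\ge1/(2q_{j+1})$. Thus $0$ and the numbers $\eta(s)$ are $1/(2q_{j+1})$-separated. Comparison with the harmonic series gives the first bound.

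Suppose now that $\gamma\in\mathcal B$ and $|\omega(\gamma,v)|\le1/(2q_j)$. Then $\omega(\gamma,\gamma_i)=0$ for $i=j-2,j-1,j$. The case $i=j$ of \eqref{eq:pair} yields $q_j|\omega(\gamma,v)|\le C4^{-j}$. The case $i=j+1$ then leaves at most $C4^{-j}q_{j+1}/q_j$ possibilities for $\omega(\gamma,\gamma_{j+1})$, and hence for $\gamma$. So any interval of length $1/(2q_j)$ contains at most $C4^{-j}q_{j+1}/q_j$ of the $\eta(s)$. Summing over the $O(q_j)$ intervals that cover their range gives the second bound.
\end{proof}

\subsection{The Nilmanifold}

Give $\mathcal H=\R^4\times\R$ the product
$$(x,z)(x',z')=(x+x',z+z'+\omega(x,x')).$$
Let $\Gamma=\Z^4\times\Z$ and $X=\Gamma\backslash\mathcal H$. The group $\mathcal H$ acts on $X$ on the right, and we set
$$Tp=p\cdot(\alpha,0).$$
The map $T$ covers the translation by $\alpha$ on $\T^4$ and commutes with the center. Moreover $\|DT^n\|\le Cn$ for $n\ge1$.

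A function $A$ has \emph{frequency} $m\in\Z$ if $A(p\cdot(0,z))=e(mz)A(p)$. Every smooth $A$ is a sum of functions $A_m$ of frequency $m$, and each $C^r$ norm of $A_m$ decays faster than any power of $m$. If $A$ has mean zero, then $A_0$ is a mean zero function on $\T^4$. By Lemma \ref{lem:dioph} it is a smooth coboundary, so its Birkhoff sums are bounded.

Suppose $s\alpha=\gamma-\delta$ with $s\in\Z$ and $\gamma\in\Z^4$. Multiplying $(x,z)(s\alpha,0)$ on the left by $(-\gamma,0)\in\Gamma$, we find that for $p=\Gamma(x,z)$
\begin{equation}\label{eq:return}
T^sp=p\cdot\bigl(-\delta,\ 2\omega(x,\gamma)+\omega(\gamma,\delta)\bigr).
\end{equation}

\begin{lem}\label{lem:L2}
If $A$ has frequency $m\ne0$, then for all finite sequences $(b_n)$,
$$\Bigl\|\sum b_nA\circ T^n\Bigr\|_2\le C\|A\|_{C^2}\Bigl(\sum|b_n|^2\Bigr)^{1/2}.$$
\end{lem}

\begin{proof}
Choose $w$ with $\omega(w,\alpha)=1$, and let $W$ generate the measure preserving flow $p\mapsto p\cdot(tw,0)$. Since $(tw,0)(n\alpha,0)=(n\alpha,0)(tw,2tn)$,
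$$W(A\circ T^n)=(WA)\circ T^n+4\pi imn\,A\circ T^n .$$
The function $WA$ also has frequency $m$. Integrating by parts twice gives $|\langle A\circ T^n,A\rangle|\le C(1+|n|)^{-2}\|A\|_{C^2}^2$, and the lemma follows.
\end{proof}

\subsection{The Fiber}

For $g\in G$ let $\|g\|$ be the largest operator norm of its components. We use two known facts about $Y$.

The first is exponential mixing of all orders \cite[Theorem 1.1]{BEG}. The required spectral gap holds because $\Lambda$ is irreducible, as noted after that theorem. For each $r\ge2$ there are $k,\kappa,C>0$ such that, for all $B_i\in C^\infty(Y)$ and $g_i\in G$,
\begin{equation}\label{eq:mix}
\Bigl|\int\prod_{i=1}^rB_i(g_iy)\,d\nu-\prod_{i=1}^r\int B_i\,d\nu\Bigr|\le C\Bigl(\min_{i\ne i'}\|g_ig_{i'}^{-1}\|\Bigr)^{-\kappa}\prod_{i=1}^r\|B_i\|_{C^k}.
\end{equation}

The second concerns the copy $h_i(t)$ of $h(t)$ in the $i$th factor of $G$. Each flow $h_i(t)$ is uniquely ergodic on $Y$. Indeed, it is the expanding horospherical subgroup of a mixing diagonal element, and $Y$ is compact \cite{Bowen,EP}.

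\subsection{Estimates for Series}

We use the Rademacher--Menshov inequality in the following form. If $\|\sum_{i\in I}f_i\|_2\le K|I|^{1/2}$ for every interval of integers $I\subset[0,N)$, then
\begin{equation}\label{eq:RM}
\Bigl\|\max_{n\le N}\Bigl|\sum_{i<n}f_i\Bigr|\Bigr\|_2\le CK\sqrt N\log(2N).
\end{equation}

Call a function on $\T$, or on $X$, \emph{lacunary} if all its frequencies belong to $\{\pm2^l:l\ge0\}$. A lacunary $f$ on $\T$ satisfies $\|f\|_4\le C\|f\|_2$ \cite[Chapter V]{Zy}. Since $|e(t)-1|^2\ge4\pi^2t^2-Ct^4$, there is an absolute constant $b_0>0$ such that, for real lacunary $f$,
\begin{equation}\label{eq:lac}
\|f\|_2=b_0\quad\Longrightarrow\quad\|e(f)-1\|_2\ge b_0.
\end{equation}

\section{The Structure of the Proof}

We prove [B1], [B2] and [B3] in Sections \ref{sec:prelim}, \ref{sec:single} and \ref{sec:multiple}. The functions $\tau_i$ will be lacunary. Assume these properties for now.

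Write $F_\xi^n(p,y)=(T^np,g_n(p)y)$. The $i$th component of $g_n(p)$ is
\begin{equation}\label{eq:gn}
h\Bigl(\sum_{l=0}^{n-1}e^{S_{n-l-1}\tau_i(T^{l+1}p)}\xi_i(T^lp)\Bigr)\,d\bigl(S_n\tau_i(p)\bigr).
\end{equation}
By [B3], for every $\xi$,
\begin{equation}\label{eq:lower}
\|g_n(p)\|\ge\exp(n^{1/4}/2)\qquad(p\in X,\ n\ge N_0).
\end{equation}
By [B1], the entries of \eqref{eq:gn} and their first derivatives are at most $\exp(n^{1/2+o(1)})$. Hence, uniformly for $\xi$ in a $C^1$-bounded set,
\begin{equation}\label{eq:upper}
\max_{n\le N}\|DF_\xi^n\|_\infty\le\exp(N^{0.6})\qquad\text{for large }N.
\end{equation}
Topological entropy is at most the dimension times the logarithm of the Lipschitz constant. Applying this to $F_\xi^N$ shows that $F_\xi$ has zero topological entropy. Two propositions remain.

\begin{prop}\label{prop:clt}
For every $\xi$, the map $F_\xi$ satisfies the invariance principle. The convergence also holds for the initial distribution $\mu'\times\nu$, for any probability measure $\mu'\ll\mu$.
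\end{prop}

\begin{prop}\label{prop:ue}
For a residual set of $\xi\in C^\infty(X,\R^{96})$, the map $F_\xi$ is uniquely ergodic.
\end{prop}

Since $\mu\times\nu$ has full support, unique ergodicity implies minimality, and Theorem \ref{thm:map} follows. Theorem \ref{thm:flow} is proved in Section \ref{sec:wm}.

\section{Preliminary Estimates}\label{sec:prelim}

We test orbit segments of $T$ against functions concentrated near central circles. Fix $\rho\in(0,1/8]$ so that $|\omega(\delta,\alpha)|\le|\delta|/(8\rho)$ for all $\delta\in\R^4$. Let $m\neq0$, and let $f\in L^2(\R^4)$ have norm $1$ and support in the ball $|x|\le\rho/|m|$. For $p\in X$ define a unit vector $\Phi_p\in L^2(X)$ by
$$\Phi_p(p\cdot(x,z))=e(mz)f(x)\qquad(|x|<1/2,\ z\in\T),$$
with $\Phi_p=0$ at all other points. When $|x'-x|<1/2$ we have
\begin{equation}\label{eq:packet}
\Phi_{p\cdot(x,z)}(p\cdot(x',z'))=e\bigl(m(z'-z-\omega(x,x'))\bigr)f(x'-x).
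\end{equation}

\begin{lem}\label{lem:packet}
For all $p$ and $N$,
$$\Bigl|\,\Bigl\|\sum_{n<N}\Phi_{T^np}\Bigr\|_2^2-N\Bigr|\le2\sum_s\min\Bigl(N,\frac1{|m\eta(s)|}\Bigr),$$
where $s$ runs over the returns less than $N$.
\end{lem}

\begin{proof}
By \eqref{eq:packet}, for $|x|\le1/4$ we have $\langle\Phi_{p\cdot(x,z)},\Phi_p\rangle=e(-mz)K(x)$, where $|K|\le1$ and $K$ does not depend on $p$.

Let $s\ge1$. The product $\langle\Phi_{T^{n+s}p},\Phi_{T^np}\rangle$ vanishes unless $s$ is a return with $|\gamma(s)-s\alpha|\le2\rho/|m|$. In that case $|2m\eta(s)|\le1/2$. By \eqref{eq:return}, the product equals $e(2mn\eta(s))$ times a number of modulus at most $1$ that is independent of $n$. Expand the square and sum these geometric progressions in $n$.
\end{proof}

\begin{lem}\label{lem:sup}
Let $A$ have frequency $m\ne0$. For large $j$, any $L\ge1$ and any $N\le Lq_j$,
$$\|S_NA\|_\infty\le Cm^2\|A\|_{C^3}\,L\,j\,2^{-j}q_{j+1}^{1/2}.$$
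\end{lem}

\begin{proof}
Cutting the sum into $O(L)$ pieces, we may assume $N\le c_0q_j$. Fix $p$. For $B$ of frequency $m$ put $\widetilde B(x)=\sum_{n<N}B(T^np\cdot(x,0))$. Then
$$\int\widetilde B\bar f\,dx=\Bigl\langle B,\sum_{n<N}\Phi_{T^np}\Bigr\rangle .$$
Take the supremum over $f$ and use Lemmas \ref{lem:packet} and \ref{lem:returns}. The $L^2$ norm of $\widetilde B$ on the ball $|x|\le\rho/|m|$ is at most $Cj2^{-j}q_{j+1}^{1/2}\|B\|_2$.

On this ball, each derivative of $\widetilde A$ of order at most three is a combination, with bounded coefficients, of functions $\widetilde{DA}$. Here $D$ runs over a fixed finite set of left invariant differential operators of order at most three. These operators preserve frequency. The Sobolev inequality on the ball bounds $|S_NA(p)|=|\widetilde A(0)|$ by $Cm^2\|\widetilde A\|_{H^3}$, which proves the lemma.
\end{proof}

If $j$ is least with $q_j\ge N$, then $q_{j+1}\le Ne^{Cj}=N^{1+o(1)}$. Summing over the frequencies proves [B1].

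\section{Cancellation from a Single Return}\label{sec:single}

We now prove [B2]. Given a large $N$, choose $j$ with
\begin{equation}\label{eq:window}
2^{-j}q_{j+1}\le N<2^{-j-1}q_{j+2}.
\end{equation}
Then $\log N\le Cj^2$. Put $\epsilon=2^{-j/4}$. By Dirichlet's theorem there are positive integers $l\le1/\epsilon$ and $s$ with $|lq_j/\theta-s|\le\epsilon$. Let $\gamma=l\gamma_j$ and $\delta=\gamma-s\alpha$. From \eqref{eq:approx} and \eqref{eq:window} we get
\begin{equation}\label{eq:small}
s\le2q_j/\epsilon,\qquad|\delta|\le C\epsilon,\qquad N|\omega(\gamma,\alpha)|\le C\epsilon .
\end{equation}

Let $A$ be smooth of mean zero, and let $m\ne0$. Below, $C_m$ denotes constants that depend on $A$ but not on $N$, and decay faster than any power of $m$. Lemma \ref{lem:sup} and \eqref{eq:window} give
\begin{equation}\label{eq:boundary}
\|S_sA_m\|_\infty\le C_m\epsilon^{-1}j\,2^{-j/2}\sqrt N=C_mj\epsilon\sqrt N .
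\end{equation}

Put $A'_m(p)=A_m(p\cdot(-\delta,0))$ and $\chi=e\bigl(2m\omega(x,\gamma)+m\omega(\gamma,\delta)\bigr)$. By \eqref{eq:return},
$$A_m\circ T^s=\chi A_m',\qquad \chi\circ T=e(\beta)\chi,\qquad\text{where }\beta=2m\omega(\alpha,\gamma).$$
Since $S_nA_m\circ T^s-S_nA_m=S_sA_m\circ T^n-S_sA_m$, we obtain
$$(\chi-1)S_nA_m=S_sA_m\circ T^n-S_sA_m-\chi\sum_{i<n}\bigl(e(i\beta)A_m'-A_m\bigr)\circ T^i .$$
In the last sum write
$$e(i\beta)A'_m-A_m=e(i\beta)(A'_m-A_m)+(e(i\beta)-1)A_m .$$
By \eqref{eq:small}, $\|A'_m-A_m\|_{C^2}\le C_m\epsilon$, and $|e(i\beta)-1|\le C|m|\epsilon$ for $i<N$. Lemma \ref{lem:L2} therefore lets us apply \eqref{eq:RM} with $K=C_m\epsilon$. Put $R_m=\max_{n\le N}|S_nA_m|$. Using also \eqref{eq:boundary}, we conclude that
$$\|(\chi-1)R_m\|_2\le C_mj^2\epsilon\sqrt N .$$

Because $\gamma\ne0$ and $\omega$ is nondegenerate, $\chi$ is uniformly distributed on the unit circle. H\"older's inequality gives
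$$\int R_m^{1/2}d\mu\le\|(\chi-1)R_m\|_2^{1/2}\Bigl(\int|\chi-1|^{-2/3}d\mu\Bigr)^{3/4}\le C_mj\epsilon^{1/2}N^{1/4}.$$
The square root is subadditive, and the sums of $A_0$ are bounded. Summing over $m$ yields
$$\int\Bigl(N^{-1/2}\max_{n\le N}|S_nA|\Bigr)^{1/2}d\mu\le C\bigl(j2^{-j/8}+N^{-1/4}\bigr)\longrightarrow0 .$$
This proves [B2].

\section{A Multiple Frequency Cocycle}\label{sec:multiple}

At time $N$, Lemma \ref{lem:packet} shows that frequencies above $e^{C\sqrt{\log N}}$ do not feel the returns. These frequencies are low enough for a $C^\infty$ function to give them weight $N^{-o(1)}$. This is how we obtain [B3].

Fix a smooth $f$ of $L^2$ norm $1$ supported in $|x|\le\rho$. Let $\Phi^l_p$ be the function of Section \ref{sec:prelim} for $m=2^l$ and the profile $m^2f(mx)$. By \eqref{eq:packet}, the map $p\mapsto\Phi_p^l\in L^2(X)$ is smooth, and its derivatives of order $r$ are $O_r(2^{lr})$.

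Let $(e_i)$ be an orthonormal basis of $L^2(X)$, and let $\zeta_{l,i}$ be independent standard complex Gaussian variables. Define
$$\Theta(p)=\sum_{l\ge0}e^{-l^{3/2}}\sum_i\zeta_{l,i}\langle e_i,\Phi^l_p\rangle .$$
By Parseval's identity the series converges in mean square in every Sobolev space, with
$$\E\|\Theta\|_{H^r}^2\le C_r\sum_le^{-2l^{3/2}}4^{lr}<\infty.$$
So $\Theta$ is almost surely smooth. Its $l$th term has frequency $2^l$. In particular $\Theta$ is lacunary and has mean zero.

For fixed $p$ and $N$, the variable $S_N\Theta(p)$ is a rotation invariant complex Gaussian of variance
$$\sum_le^{-2l^{3/2}}\Bigl\|\sum_{n<N}\Phi^l_{T^np}\Bigr\|_2^2 .$$
Let $N$ be large and let $j$ be least with $N\le c_0q_j$. Then $j^2q_{j+1}/N\le e^{Cj}$. By Lemmas \ref{lem:packet} and \ref{lem:returns}, there is $l\le Cj$ for which the squared norm above is at least $N/2$. As $\log N\asymp j^2$, the variance is at least $N^{1-o(1)}$, uniformly in $p$. Hence
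$$\Prob\bigl(|S_N\Theta(p)|\le3N^{1/4}\bigr)\le N^{-1/2+o(1)}.$$

Take independent copies $\Theta_1,\dots,\Theta_{24}$, and an $N^{-2}$-dense subset of $X$ with $O(N^{10})$ points. The probability that $\max_i|S_N\Theta_i|\le3N^{1/4}$ at some point of this set is at most $N^{10-12+o(1)}$, which is summable in $N$. The Lipschitz constant of $S_N\Theta_i$ is at most $CN^2\|\Theta_i\|_{C^1}$. So almost surely, for all large $N$,
$$\max_i|S_N\Theta_i(p)|\ge2N^{1/4}\qquad\text{for every }p\in X.$$
Fix such a realization. The $96$ lacunary functions $\pm\operatorname{Re}\Theta_i$, $\pm\operatorname{Im}\Theta_i$ satisfy [B3]. This completes the proof of Theorem \ref{thm:base}.

\section{The Skew Product}

Call a function $A$ on $M$ \emph{centered} if $\int A(p,y)\,d\nu(y)=0$ for every $p$.

\subsection{The Limit Law of the Birkhoff Sums}

We prove Proposition \ref{prop:clt}. A smooth function of mean zero is the sum of a centered function and a mean zero function on $X$. By [B2] the second summand does not affect the limit, under $\mu$ or under $\mu'$. So let $A$ be smooth, real and centered. Fix $p\in X$ and consider the random variables
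$$Z_n(y)=A(T^np,g_n(p)y)$$
on $(Y,\nu)$. It suffices to prove convergence for each $p$, with a limit independent of $p$.

\begin{lem}\label{lem:cum}
For each $r\ge2$ there are $c,C>0$, independent of $p$, with the following property. If $n_1\le\dots\le n_r$ and $D=n_r-n_1$, then the joint cumulant of $Z_{n_1},\dots,Z_{n_r}$ has modulus at most $C\exp(-cD^c)$.
\end{lem}

\begin{proof}
We may assume that $D$ is large. Put $L_i=(D/r)^{8^{i-r}}$ for $0\le i\le r$. One of the $r$ intervals $[L_i,L_{i+1})$ contains none of the $r-1$ gaps between consecutive times. Call it $[L,L^8)$. Cut the sequence of times at every gap of length at least $L^8$. The largest gap is at least $D/r\ge L^8$, so we obtain at least two clusters. Each has diameter at most $rL$.

Let $n_*$ be the first time in a cluster. Any product of variables from that cluster has the form $B(g_{n_*}(p)y)$. Since $\|g_n\|\le e^{Cn}$, we have $\|B\|_{C^k}\le Ce^{CL}$ for each fixed $k$. For first times $n_*>n_*'$ of different clusters, \eqref{eq:lower} gives
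$$\|g_{n_*}(p)g_{n_*'}(p)^{-1}\|=\|g_{n_*-n_*'}(T^{n_*'}p)\|\ge e^{L^2/2}.$$
By \eqref{eq:mix}, the expectation of the product of any subfamily of $Z_{n_1},\dots,Z_{n_r}$ factors over the clusters, up to an error $O(e^{CL-cL^2})$.

The joint cumulant is a fixed polynomial in these expectations, and it vanishes when the clusters are independent. It is therefore $O(e^{CL-cL^2})$. Since $L\ge(D/r)^{8^{-r}}$, the lemma follows.
\end{proof}

Let $w$ be a real step function on $[0,1]$ and put $V_N=N^{-1/2}\sum_{n<N}w(n/N)Z_n$. This variable has mean zero. By Lemma \ref{lem:cum}, its cumulant of order $r\ge3$ is $O(N^{1-r/2})$.

For $l\ge0$ the covariance of $Z_n$ and $Z_{n+l}$ is $v_l(T^np)$, where
$$v_l(p)=\int A(p,y)A(F_\xi^l(p,y))\,d\nu(y).$$
The functions $v_l$ are continuous and $\sum\|v_l\|_\infty<\infty$. Unique ergodicity of $T$ and dominated convergence give
$$\operatorname{var}V_N\to\sigma^2(A)\int_0^1w^2,\qquad\sigma^2(A)=\int v_0\,d\mu+2\sum_{l\ge1}\int v_l\,d\mu .$$
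By the method of moments, the finite dimensional distributions converge to those of $\sigma(A)$ times Brownian motion. Lemma \ref{lem:cum} with $r=2,4$ also gives $\int|\sum_{n\in I}Z_n|^4d\nu\le C|I|^2$ for every interval $I$. Kolmogorov's criterion gives tightness in $C[0,1]$.

It remains to find $A$ with $\sigma(A)>0$. Fix a smooth real $B$ on $Y$ with $\int B\,d\nu=0$ and $\int B^2d\nu=1$. Given $l_0\ge N_0$, take a smooth real $\psi$ on $X$ with $\|\psi\|_2=1$ and with support so small that $\psi\cdot\psi\circ T^l=0$ for $0<l<l_0$. For $A(p,y)=\psi(p)B(y)$, \eqref{eq:mix} and \eqref{eq:lower} give
$$\sigma^2(A)\ge1-C\sum_{l\ge l_0}\exp(-cl^{1/4}),$$
with constants independent of $\psi$. This is positive for large $l_0$, and Proposition \ref{prop:clt} is proved.

\subsection{Proof of Unique Ergodicity}

We prove Proposition \ref{prop:ue}. For a smooth real centered $A$ and $\epsilon>0$, let $\mathcal O(A,\epsilon)$ be the set of $\xi$ for which the Birkhoff sums under $F_\xi$ satisfy $\|S_NA\|_\infty<\epsilon N$ for some $N$. This set is open.

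\begin{lem}
The set $\mathcal O(A,\epsilon)$ is dense in $C^\infty(X,\R^{96})$.
\end{lem}

\begin{proof}
We perturb $\xi$ at random. The chance that a given orbit is badly distributed will be small enough for a union bound over all distinguishable orbits.

Fix $\xi^0$ and $r\ge1$, and let $N$ be large. Put $P=N^{b+1}$, with $b$ as in Lemma \ref{lem:dioph}. Take a smooth partition of unity $(\psi_k)$ on $\T^4$ adapted to the grid of mesh $1/P$. We require that the supports have diameter $O(1/P)$, that $\|\psi_k\|_{C^r}\le CP^r$, and that at most $16$ of the functions are nonzero at any point. Lift it to $X$. By Lemma \ref{lem:dioph}, an orbit segment $p,\dots,T^{N-1}p$ meets each support at most once. Let
$$\xi=\xi^0+P^{-r-1}\sum_kw_k\psi_k,$$
where the $w_k$ are independent and uniform in $[-1,1]^{96}$. Then $\|\xi-\xi^0\|_{C^r}\le C/P$ for every choice of the $w_k$.

Fix $(p,y)$, and now regard $Z_n=A(F_\xi^n(p,y))$ as a function of the $w_k$. Let $\mathcal F_n$ be generated by those $w_k$ with $\psi_k(T^lp)\ne0$ for some $0\le l<n$. Then $Z_n$ is $\mathcal F_n$-measurable.

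Put $D=\lfloor N^{0.1}\rfloor$. Let $D\le n<N$ and $l=n-D$. Choose $k$ with $\psi_k(T^lp)\ge1/16$. By [B3], choose $i$ with $S_{D-1}\tau_i(T^{l+1}p)\ge(D-1)^{1/4}$. Freeze all random coordinates except the $i$th coordinate $w$ of $w_k$. The frozen coordinates include those generating $\mathcal F_l$. By \eqref{eq:gn},
$$g_n(p)y=h_i(Lw)y',\qquad L\ge\tfrac1{16}P^{-r-1}\exp\bigl((D-1)^{1/4}\bigr),$$
where $y'$ and $L$ do not depend on $w$. This lower bound tends to infinity with $N$. The flows $h_i$ are uniquely ergodic, and the functions $A(p',\cdot)$, $p'\in X$, form a compact family with mean zero. So for large $N$, uniformly in $p$, $y$ and $n$,
$$|\E(Z_n\mid\mathcal F_{n-D})|\le\epsilon/8 .$$

Along each residue class of $n$ modulo $D$, the variables $Z_n-\E(Z_n\mid\mathcal F_{n-D})$ are bounded martingale differences. By Azuma's inequality, their sum exceeds $\epsilon N/(8D)$ in modulus with probability at most $2\exp(-cN/D)$. The first $D$ terms of $S_NA$ contribute $o(N)$. Hence
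$$\Prob\bigl(|S_NA(p,y)|>\epsilon N/2\bigr)\le2D\exp(-cN^{0.9}).$$

Take an $\exp(-2N^{0.6})$-dense subset of $M$ with at most $\exp(CN^{0.6})$ points. With positive probability $|S_NA|\le\epsilon N/2$ on this whole set. By \eqref{eq:upper}, it then follows that $\|S_NA\|_\infty<\epsilon N$. Thus $\mathcal O(A,\epsilon)$ meets every $C^r$ neighborhood of $\xi^0$.
\end{proof}

Intersect the sets $\mathcal O(A,1/n)$ over $n\ge1$ and over a countable uniformly dense family of smooth centered functions. The result is residual. For $\xi$ in it, every invariant probability measure gives integral zero to every continuous centered function. Its projection to $X$ is $\mu$, since $T$ is uniquely ergodic. So it equals $\mu\times\nu$. This proves Proposition \ref{prop:ue} and Theorem \ref{thm:map}.

\subsection{Proof of Weak Mixing}\label{sec:wm}

We prove Theorem \ref{thm:flow}. Fix a uniquely ergodic $F=F_\xi$. By [B3] and the pigeonhole principle, there is an index $i$ such that for infinitely many $n$ the set
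$$X_n=\Bigl\{p:\int_\T|S_n\tau_i(p\cdot(0,z))|^2dz\ge\frac{\sqrt n}{96}\Bigr\}$$
has measure at least $1/96$. Let $\varphi=\bar\varphi+\tau_i$, where the constant $\bar\varphi$ makes $\varphi$ positive. The special flow over $F$ under $\varphi$ is a smooth volume preserving flow on the mapping torus. It inherits minimality, unique ergodicity and zero entropy from $F$.

Let $B$ be a smooth mean zero observable for the flow. Then $A=\int_0^{\varphi}B(\cdot,t)\,dt$ is smooth on $M$ and has mean zero, and every such $A$ arises in this way. The integral of $B$ over an orbit segment of length $t$ equals $S_nA+O(1)$, where $n=t/\bar\varphi+o(t)$ uniformly. The initial point in $M$ has distribution $(\varphi\mu/\bar\varphi)\times\nu$. Proposition \ref{prop:clt} therefore gives the invariance principle for the flow, with variance $\sigma^2(A)/\bar\varphi$.

Suppose the flow has an eigenvalue $\lambda\ne0$. Then $\Psi\circ F=e(\lambda\varphi)\Psi$ for some Borel function $\Psi$ of modulus one. Since $\varphi$ depends only on $p$, the centered part $\Psi'$ of $\Psi$ satisfies the same equation. Hence
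$$\|\Psi'\|_2^2=\int\Bigl|\int(\Psi'\circ F^n)\,\overline{\Psi'}\,d\nu\Bigr|\,d\mu .$$
The right side tends to zero by \eqref{eq:mix}, \eqref{eq:lower} and approximation of $\Psi'$ by smooth centered functions. Thus $\Psi$ is a function on $X$.

Write $\Psi_p(z)=\Psi(p\cdot(0,z))$. Translation is continuous in $L^2(\T)$. So there is $t_0>0$ such that
\begin{equation}\label{eq:osc}
\sup_{0\le t\le t_0}\|\Psi_p(\cdot+t)-\Psi_p\|_2\le b_0/3
\end{equation}
outside a set of $p$ of measure $1/200$. Take a large $n$ with $\mu(X_n)\ge1/96$. We can choose $p\in X_n$ such that \eqref{eq:osc} holds at both $p$ and $T^np$, and such that
$$e\bigl(\lambda(n\bar\varphi+f)\bigr)=\Psi_{T^np}/\Psi_p\quad\text{a.e. on }\T,\qquad\text{where }f(z)=S_n\tau_i(p\cdot(0,z)).$$
The functions $f_t=\lambda(f(\cdot+t)-f)$ are real and lacunary. By \eqref{eq:osc},
$$\|e(f_t)-1\|_2\le2b_0/3\qquad(0\le t\le t_0).$$

On the other hand, the average of $|e(mt)-1|^2$ over $[0,t_0]$ is bounded below, uniformly in $m\ne0$. So the average of $\|f_t\|_2^2$ is at least $c\lambda^2\sqrt n$, which exceeds $b_0^2$ for large $n$. Since $f_0=0$, some $t\in[0,t_0]$ has $\|f_t\|_2=b_0$. This contradicts \eqref{eq:lac}. The flow is therefore weak mixing.

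\section{Final Comments}

The manifold in Theorem \ref{thm:map} has dimension $293$, and we have not tried to lower it. The translation $T$ is real analytic, but our constructions of $\tau$ and $\xi$ give only $C^\infty$ functions. The map $F$ has a torus translation as a factor, so weak mixing is obtained only for the flow. We do not know whether the diffeomorphism in Theorem \ref{thm:map} can be made real analytic, or mixing.

\end{document}
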